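\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{biglemma}[theorem]{Lemma}
\newtheorem{bigdefinition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\bd}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\SH}{\mathit{SH}}
\newcommand{\set}[1]{\left\{#1\right\}}

\begin{document}
\title[The strong Arnol'd chord conjecture in $\R^{2n}$]{The strong Arnol'd chord conjecture for the boundary of a strictly convex domain in $\R^{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

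\begin{abstract}
We prove the strong Arnol'd chord conjecture for every strictly convex domain in $\R^{2n}$, $n\ge 2$: each closed Legendrian in the boundary bounds a Reeb chord shorter than all closed Reeb orbits. Nothing is assumed about the Reeb flow or the topology of the Legendrian. The same holds for any convex domain, unless every systole can be translated inside the boundary along a symplectic plane. In $\R^{4}$ we classify the convex counterexamples. We also show that the Gutt--Hutchings capacities of a uniformly convex domain satisfy $\limsup c_{k}/k<c_{1}$, which proves a conjecture of Cant.
\end{abstract}
\maketitle

\section{Introduction}

In this paper a \emph{convex domain} is a compact convex set $\Omega\subset\R^{2n}=\C^{n}$, $n\ge2$, with smooth boundary and with the origin in its interior. The primitive $\lambda=\frac12\sum(x_{j}dy_{j}-y_{j}dx_{j})$ of $\omega$ restricts to a contact form on $\bd\Omega$, with Reeb vector field $R$ and Reeb flow $\phi_{t}$. Closed orbits exist by \cite{Rab78,Wei78}, and one of least period is called a \emph{systole}. The \emph{strong Arnol'd chord conjecture} \cite{Arn86} asks that every closed Legendrian $L\subset\bd\Omega$ bound a Reeb chord whose two endpoints are different. We call $\Omega$ \emph{strictly convex} if $\bd\Omega$ contains no line segment, and \emph{uniformly convex} if the second fundamental form of $\bd\Omega$ is positive definite. The second condition implies the first. Our main result is:

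\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^{2n}$, $n\ge2$, be a strictly convex domain. Every closed Legendrian $L\subset\bd\Omega$ bounds a Reeb chord which is strictly shorter than a systole. Such a chord cannot be closed, so the strong Arnol'd chord conjecture holds for $\Omega$.
\end{theorem}

Mohnke \cite{Moh01} proved that some chord always exists, and Ziltener \cite{Zil16} proved the strong conjecture for the round sphere. The two closest earlier results both concern uniformly convex domains. Kang \cite[Theorem 1.2]{Kan26} obtains the conclusion of Theorem \ref{thm:main} when the space of systoles has a Morse--Bott component, and Cant \cite[Theorem 1]{Can26} obtains it when $n=2$. Theorem \ref{thm:main} contains both. For special domains or special classes of Legendrians, chord lengths have been estimated by means of capacities in \cite{CM18,KZ24,FL26,Can26}.

The conjecture is false for general star-shaped domains, by an example of Hutchings \cite[Remark 1.3(b)]{Kan26}. Moreover, long ellipsoids show that the ratio of the shortest chord to the systole can be arbitrarily close to $1$ \cite[Remark 1.3(a)]{Kan26}.

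Our proof uses neither Floer homology nor capacities. It applies Gromov's inhomogeneous Cauchy--Riemann equation \cite[\S2.3.B]{Gro85} to the Lagrangians constructed in \cite{Moh01}, with an inhomogeneous term built from a systole. It also shows how much convexity is really needed.

\begin{bigdefinition}
The \emph{translation set} of a systole $\gamma$ is the compact convex set $V(\gamma)=\set{v\in\R^{2n}:\gamma+v\subset\Omega}$.
\end{bigdefinition}

We will see that each $\gamma+v$, $v\in V(\gamma)$, lies in $\bd\Omega$ and is again a systole. In particular $V(\gamma)=\set{0}$ if $\Omega$ is strictly convex, and Theorem \ref{thm:main} is a special case of:

\begin{theorem}\label{thm:isotropic}
Let $\Omega\subset\R^{2n}$, $n\ge2$, be a convex domain. Suppose that $V(\gamma)$ spans an isotropic subspace for some systole $\gamma$. Then every closed Legendrian $L\subset\bd\Omega$ bounds a Reeb chord which is strictly shorter than $\gamma$.
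\end{theorem}

The hypothesis holds whenever $\bd\Omega$ contains no flat triangle of non-zero symplectic area. A single symplectic plane of translations is enough to destroy the conclusion, in every dimension:

\begin{example}
Write $D(a)\subset\C$ for the disk of area $a$, and let $E\subset\C^{n-1}$ be the ellipsoid $E(1,2,\dots,2)$. Choose a convex domain with $E\times D(2)\subset\Omega\subset E\times D(3)$. It contains the ball of capacity $1$, so $\gamma=\bd D(1)\times\set{0}$ is a systole, and $V(\gamma)$ is a disk in the last coordinate plane. The Lagrangian subspace $\set{(z,x,\bar z):z\in\C,\ x\in\R^{n-2}}$ meets $\bd\Omega$ in a Legendrian sphere, whose points move by $(e^{2\pi it}z,e^{\pi it}x,\bar z)$. All of its chords have integer length, so none is shorter than $\gamma$.
\end{example}

For $n=2$ this is the polydisk example of \cite[\S1]{Can26}. In that dimension it turns out to be the only kind of convex counterexample:

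\begin{theorem}\label{thm:R4}
Let $\Omega\subset\R^{4}$ be a convex domain, and let $\gamma$ be a systole, of length $c$. For a Legendrian knot $L\subset\bd\Omega$, the following are equivalent:
\begin{enumerate}
\item $L$ bounds no chord with distinct endpoints;
\item $L$ bounds no chord of length less than $c$;
\item $L$ lies in the union of the orbits $\gamma+v$, $v\in V(\gamma)$, and meets each of them at most once.
\end{enumerate}
Such a knot exists if and only if $V(\gamma)$ contains a smoothly embedded closed disk of symplectic area $c$. Thus the strong Arnol'd chord conjecture holds for $\Omega$ exactly when $V(\gamma)$ contains no such disk.
\end{theorem}

Our last result concerns the capacities $c_{k}$ of \cite{GH18}, with rational coefficients. It proves \cite[Conjecture 11]{Can26}, with $\limsup$ in place of $\liminf$.

\begin{theorem}\label{thm:GH}
If $\Omega\subset\R^{2n}$, $n\ge2$, is uniformly convex, then:
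\begin{equation*}
\limsup_{k\to\infty}\frac{c_{k}(\Omega)}{k}<c_{1}(\Omega).
\end{equation*}
\end{theorem}

Here $c_{1}(\Omega)$ is the length of a systole. By \cite[Theorem 4]{Can26}, each E3 Legendrian in the sense of that paper, for instance each aspherical one, bounds a chord of length at most $\liminf c_{k}(\Omega)/k$. For these Legendrians and uniformly convex $\Omega$, the gap in Theorem \ref{thm:main} is therefore bounded below independently of $L$.

\subsection{Outline of proof}

Fix a convex domain $\Omega$ and a systole $\gamma:\R/c\Z\to\bd\Omega$. Abbreviate $V=V(\gamma)$, let $W$ be the linear span of $V$, and define:
\begin{equation*}
\iota:\R/c\Z\times W\to\C^{n},\qquad \iota(t,v)=\gamma(t)+v.
\end{equation*}

\begin{biglemma}\label{lem:translates}
Each $\gamma+v$, $v\in V$, is a systole, and $\iota$ is injective on $\R/c\Z\times V$. Moreover $\omega(v,\dot\gamma(t))=0$ for all $v\in W$ and all $t$.
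\end{biglemma}

Given a closed Legendrian $L$, consider the compact set $P=L\cap\iota(\R/c\Z\times V)$. By the lemma there are unique continuous maps $\tau:P\to\R/c\Z$ and $\nu:P\to V$ such that:
\begin{equation*}
x=\gamma(\tau(x))+\nu(x)\quad\text{for all }x\in P.
\end{equation*}
We call $\tau$ the \emph{phase}. If $L$ has no chord shorter than $c$, then it meets each orbit $\gamma+v$ at most once, and so $\nu$ is injective. Theorems \ref{thm:main}, \ref{thm:isotropic} and \ref{thm:R4} all follow from:

\begin{theorem}\label{thm:phase}
Suppose that $L$ bounds no chord of length less than $c$, and that $P\ne L$. Then the phase does not lift to a continuous map $P\to\R$.
\end{theorem}

In the strictly convex case $P$ has at most one point, so the phase certainly lifts, and this gives Theorem \ref{thm:main}.

The idea behind Theorem \ref{thm:phase} is as follows. Without short chords, Mohnke's construction gives Lagrangians $\Lambda\simeq L\times S^{1}$ in $\Omega$ on which every non-constant holomorphic disk has area at least $a$, with $a$ as close to $c$ as we like. We study holomorphic disks with boundary on the moving Lagrangian $\Lambda-s\gamma(t)$, where $t$ runs backwards around the boundary. Convexity bounds their energy by $c-c(1-s)^{2}$, so the solutions which exist at $s=0$ must bubble before $s$ exceeds $2$. The bubble takes almost all of the energy, and what remains is a loop in $\Lambda$ close to a translate of $\gamma$.

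To reach a contradiction we impose constraints at \emph{two} boundary points, one for each factor of $L\times S^{1}$. There is only enough energy for one bubble, so one of the two constraints survives. If the phase lifts, both constraints can be placed where no translate of $\gamma$ satisfies them.

Bounding the area of a bubble by means of Gromov's equation goes back to Sikorav \cite{Sik91}; see also \cite{Che98}. Pairing a loop with the velocity of a closed characteristic is in the spirit of Clarke duality \cite{Cla79}, whose relation with Floer theory is developed in \cite{AK22}.

\begin{remark}
Convexity enters the proofs of Theorems \ref{thm:isotropic} and \ref{thm:phase} only through inequality \eqref{eq:support} below, and only for $x\in\gamma$. They therefore hold for any star-shaped domain which lies on one side of each of its tangent hyperplanes along the systole $\gamma$.
\end{remark}

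\subsection{Further questions}

The proof of Theorem \ref{thm:main} uses the geometry of the given Legendrian, and does not produce a gap which is uniform in $L$. We leave open:

\begin{question}
Let $\Omega\subset\R^{2n}$ be uniformly convex and $n\ge3$. Is there $\delta>0$ such that every closed Legendrian, E3 or not, bounds a chord of length at most $c_{1}(\Omega)-\delta$?
\end{question}

For $n\ge3$ we also do not know a necessary and sufficient condition on a convex domain, like the one in Theorem \ref{thm:R4}.

\section{Proofs}

We prove Lemma \ref{lem:translates} in \S\ref{sec:translates}. The two analytic ingredients are in \S\ref{sec:disks} and \S\ref{sec:small}, and they are combined in \S\ref{sec:phase} to prove Theorem \ref{thm:phase}. The applications to chords follow in \S\ref{sec:isotropic} and \S\ref{sec:R4}. Theorem \ref{thm:GH} is independent of the rest, and is proved in Appendix \ref{sec:GH}.

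\subsection{Proof of Lemma \ref{lem:translates}}\label{sec:translates}

We have $\lambda_{z}=\frac12\omega(z,-)$. For $x\in\bd\Omega$, the functional $\omega(-,R(x))$ has kernel $T_{x}\bd\Omega$ and takes the value $2$ at $x$. By convexity:
\begin{equation}\label{eq:support}
\omega(z,R(x))\le2\quad\text{for all }z\in\Omega.
\end{equation}
If equality holds, then $z$ lies on the supporting hyperplane at $x$. In that case $z\in\bd\Omega$ and $T_{z}\bd\Omega=T_{x}\bd\Omega$, and the normalization $\omega(z,R(z))=2$ gives $R(z)=R(x)$.

Let $v\in V$. Taking $x=\gamma(t)$ and $z=\gamma(t)+v$ gives $\omega(v,\dot\gamma(t))\le0$. This function of $t$ has integral zero, so it vanishes. Thus equality holds in \eqref{eq:support}, and $\gamma+v$ is a Reeb orbit of period $c$.

If $\gamma(t)+v=\gamma(t')+v'$ with $v,v'\in V$, then the orbits $\gamma(t+\cdot)+v$ and $\gamma(t'+\cdot)+v'$ coincide. Averaging over a period gives $v=v'$, and then $t=t'$ because a systole is simple.\hfill$\square$

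\medskip
We record two consequences. First, let $U$ be the span of the vectors $\dot\gamma(t)$. Since $\int_{\gamma}\lambda\ne0$, it is not isotropic. Hence:
\begin{equation}\label{eq:plane}
U\text{ contains a symplectic plane, and }W\subset U^{\omega}.
\end{equation}
Second, $\ell=\frac12\omega(\gamma(t),-)|_{W}$ does not depend on $t$, and expanding $\iota^{*}\lambda=\frac12\omega(\gamma+v,\dot\gamma\,dt+dv)$ gives:
\begin{equation}\label{eq:pullback}
\iota^{*}\lambda=dt+d\ell+\lambda|_{W}.
\end{equation}

\subsection{Disks with a moving boundary condition}\label{sec:disks}

Let $\D$ be the closed unit disk. For a smooth map $u:\D\to\C^{n}$ put:
\begin{equation*}
A(u)=\int_{\D}u^{*}\omega=\frac12\int_{\bd\D}\omega(u,du).
\end{equation*}
Holomorphic maps are understood to be smooth up to the boundary. If $w=\sum b_{j}z^{j}$ is holomorphic, then $A(w)=\pi\sum j|b_{j}|^{2}\ge0$.

Fix an open arc $I\subset\bd\D$ which is not dense, and two distinct points $\zeta_{0},\zeta_{1}\in I$. Choose a smooth map $\kappa:\bd\D\to\R/c\Z$ of degree $-1$ such that $d\kappa\le0$ everywhere and $\kappa=c/2$ on $I$. Let $\beta:[0,1]\to[0,1]$ be smooth, zero near $0$, with $\beta(1)=1$. For $\theta\in\R$ define:
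\begin{equation*}
G_{\theta}:\D\to\C^{n},\qquad G_{\theta}(z)=\beta(|z|)\,\gamma\big(\theta+\kappa(z/|z|)\big).
\end{equation*}
Thus $G_{\theta}(0)=0$, and $G_{\theta}|_{\bd\D}$ runs once backwards around $\gamma$, pausing at the point $\gamma(\theta+c/2)$ along $I$.

\begin{lemma}\label{lem:energy}
If $u(\bd\D)\subset\Omega$ and $s\ge0$, then:
\begin{equation*}
A(u-sG_{\theta})+c(1-s)^{2}\le c+A(u).
\end{equation*}
\end{lemma}
\begin{proof}
Let $g=G_{\theta}|_{\bd\D}$, so that $dg=R(g)\,d\kappa$ and $A(G_{\theta})=\int d\kappa=-c$. Integration by parts gives $\int\omega(g,du)=\int\omega(u,dg)$, and therefore:
\begin{equation*}
A(u-sG_{\theta})=A(u)+s\int_{\bd\D}\omega(u,R(g))\,(-d\kappa)-s^{2}c.
\end{equation*}
By \eqref{eq:support} the integral is at most $2c$, and $2sc-s^{2}c=c-c(1-s)^{2}$.
\end{proof}

We use Gromov compactness in the following form. It is obtained by applying convergence modulo bubbling to the graphs of the maps; see \cite[\S2.3.B]{Gro85} and \cite[\S4.6, \S9.2]{MS12}.

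\begin{lemma}[Gromov]\label{lem:compactness}
Let $\Lambda\subset\C^{n}$ be a closed Lagrangian on which every non-constant holomorphic disk has area at least $a$. Let $u_{j}:(\D,\bd\D)\to(\C^{n},\Lambda)$ be smooth maps with $A(u_{j})=0$, such that $\dbar u_{j}$ converges in $C^{\infty}$. Then there are a finite set $Z\subset\bd\D$ and a smooth map $u:(\D,\bd\D)\to(\C^{n},\Lambda)$ such that a subsequence converges to $u$ in $C^{\infty}_{\mathrm{loc}}(\D\setminus Z)$, and $A(u)\le-a\cdot\#Z$.\hfill$\square$
\end{lemma}

\begin{proposition}\label{prop:disks}
Let $\Lambda\subset\Omega$ be a closed Lagrangian such that all periods of $\lambda|_{\Lambda}$ lie in $a\Z$, where $a>c/2$. Let $Y_{0},Y_{1}\subset\Lambda$ be closed submanifolds which meet transversally in exactly one point, and let $\Theta:\C^{n}\to\R$ be smooth and bounded. Then there are $s\ge0$ and a smooth map $u:(\D,\bd\D)\to(\C^{n},\Lambda)$ such that:
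\begin{enumerate}
\item $w=u-sG_{\Theta(u(0))}$ is holomorphic;
\item $A(w)+c(1-s)^{2}\le c-a$;
\item $u(\zeta_{0})\in Y_{0}$ or $u(\zeta_{1})\in Y_{1}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\mathcal{B}$ be the Banach manifold of maps $u\in W^{1,4}(\D,\C^{n})$ such that $u|_{\bd\D}$ is a contractible loop in $\Lambda$, and such that both $u(\zeta_{0})\in Y_{0}$ and $u(\zeta_{1})\in Y_{1}$. Consider the smooth map:
\begin{equation*}
F:[0,3]\times\mathcal{B}\to L^{4}(\D,\C^{n}),\qquad F(s,u)=\dbar u-s\,\dbar G_{\Theta(u(0))}.
\end{equation*}
The operator $\dbar$ with boundary condition $u^{*}T\Lambda$ has index $n$, as the Maslov index is zero. The two constraints have total codimension $n$, and the second term of $F$ has a derivative of finite rank. Hence $F$ is Fredholm of index $1$. Its zeros are smooth by elliptic regularity, and they satisfy $A(u)=0$.

By Lemma \ref{lem:energy}, every zero has $c(1-s)^{2}\le c$, so $s\le2$. A zero with $s=0$ is a holomorphic disk of zero area, so it is the constant at the point $y\in Y_{0}\cap Y_{1}$. At this zero the derivative of $F(0,-)$ has index $0$, and its kernel consists of the constants in $T_{y}Y_{0}\cap T_{y}Y_{1}=0$. It is therefore invertible.

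We claim that $F^{-1}(0)$ is not compact. Suppose it is. Fredholm maps are locally proper, so $F$ is proper on the closure of some open neighbourhood $\mathcal{U}$ of $F^{-1}(0)$ contained in $\set{s<3}$. By the Sard--Smale theorem \cite{Sma65} there are arbitrarily small regular values $h$. For small enough $h$, the set $F^{-1}(h)\cap\mathcal{U}$ is a compact $1$-manifold. By properness and the inverse function theorem it has exactly one point with $s=0$, and this is its only boundary point. That is impossible, and the claim follows.

Choose zeros $(s_{j},u_{j})$ with no convergent subsequence. We may assume that $s_{j}\to s$ and that $\Theta(u_{j}(0))$ converges, so that Lemma \ref{lem:compactness} applies. The resulting set $Z$ is non-empty. Since $0\notin Z$, the limit $u$ satisfies (1), and Lemma \ref{lem:energy} gives:
\begin{equation*}
0\le A(w)+c(1-s)^{2}\le c-a\cdot\#Z.
\end{equation*}
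As $a>c/2$, the set $Z$ is a single point, which proves (2). At least one $\zeta_{i}$ lies outside $Z$, and for it $u(\zeta_{i})=\lim u_{j}(\zeta_{i})\in Y_{i}$. This proves (3).
\end{proof}

\subsection{Disks of small energy}\label{sec:small}

Small energy does not by itself control the boundary values of a holomorphic disk pointwise, and our Lagrangians will degenerate. The next lemma shows that control on the boundary condition near a single point is enough. Its proof is the usual monotonicity argument; compare \cite{Sik94}.

\begin{lemma}\label{lem:small}
Let $\Sigma\subset\C^{n}$ be an embedded Lagrangian, not necessarily closed, and let $O\subset\C^{n}$ be a neighbourhood of a point $p\in\Sigma$. Suppose $f_{k}:\D\to\C^{n}$ are holomorphic, with:
\begin{equation*}
f_{k}(I)\cap O\subset\Sigma,\qquad f_{k}(0)\to p,\qquad A(f_{k})\to0.
\end{equation*}
Then $f_{k}(\zeta)\to p$ for every $\zeta\in I$.
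\end{lemma}
\begin{proof}
In a Darboux chart at $p$ in which $\Sigma$ is $\R^{n}$, the form $\mu=-\sum y_{j}dx_{j}$ is a primitive of $\omega$ which vanishes at the points of $\Sigma$. Let $r>0$ be so small that the closed ball $B$ of radius $4r$ about $p$ lies in this chart and in $O$. There is a constant $C$ such that $|\int_{\alpha}\mu|\le C\,\mathrm{length}(\alpha)^{2}$ whenever $\alpha$ is a loop in $B$, or an arc in $B$ with an endpoint on $\Sigma$. For loops this is the isoperimetric inequality, and for arcs it holds because $\mu$ is Lipschitz and vanishes on $\Sigma$. We show that $|f_{k}(\zeta)-p|<2r$ for large $k$.

Expanding in power series gives:
\begin{equation*}
\int_{0}^{2\pi}\!\!\int_{0}^{1}|f_{k}'(\rho e^{i\varphi})|^{2}\,d\rho\,d\varphi\le2A(f_{k})\to0.
\end{equation*}
So we can find $\zeta_{k}^{\pm}\in I$, one on each side of $\zeta$, such that the images of the radii $[0,\zeta_{k}^{\pm}]$ have lengths tending to zero. For large $k$ these images lie in the open ball of radius $r$ about $p$. Let $S$ be the sector bounded by the two radii and by the subarc of $I$ between them.

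Suppose $|f_{k}(\zeta)-p|\ge2r$. Then some point of this subarc is sent to a point $q$ with $|q-p|=2r$. For $0<\rho\le r$ let $S_{\rho}=S\cap\set{|f_{k}-q|\le\rho}$. This set misses the two radii and is mapped into $B$. Put $\mathcal{A}(\rho)=\int_{S_{\rho}}f_{k}^{*}\omega$, which is positive because $f_{k}$ is not constant.

For almost every $\rho$, the level set $S\cap\set{|f_{k}-q|=\rho}$ is a finite union of circles and of arcs with endpoints on $I$. Let $l(\rho)$ be the total length of their images. The rest of $\bd S_{\rho}$ lies in $I$, and $f_{k}^{*}\mu$ vanishes there. Stokes' theorem gives $\mathcal{A}\le Cl^{2}$, and the coarea formula gives $\mathcal{A}'\ge l$. Hence $(\sqrt{\mathcal{A}})'\ge1/(2\sqrt{C})$ almost everywhere. Since $\mathcal{A}$ is non-decreasing, we get $A(f_{k})\ge\mathcal{A}(r)\ge r^{2}/(4C)$, which is false for large $k$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:phase}}\label{sec:phase}

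Suppose that $L$ has no chord shorter than $c$, that $x_{0}\in L\setminus P$, and that $\tilde\tau:P\to\R$ is a continuous lift of the phase. Since $\nu$ is a homeomorphism from $P$ onto a compact subset of $\C^{n}$, the Tietze theorem and smoothing provide a smooth bounded function $\Theta:\C^{n}\to\R$ with:
\begin{equation}\label{eq:Theta}
|\Theta(\nu(x))-\tilde\tau(x)|<c/4\quad\text{for all }x\in P.
\end{equation}
(In the strictly convex case $\Theta$ can be taken to be constant.)

\medskip\noindent\emph{Step 1: Mohnke's Lagrangians.} Define:
\begin{equation*}
\Phi:L\times[0,1]\times[0,c]\to\Omega,\qquad\Phi(x,r,t)=\sqrt{r}\,\phi_{t}(x),
\end{equation*}
and let $X$ be its compact image. On $L\times(0,1]\times(0,c)$ the map $\Phi$ is an immersion with $\Phi^{*}\lambda=r\,dt$. It is injective there because $L$ has no chord shorter than $c$.

For large $k$, let $\Gamma_{k}$ be the boundary of the rectangle $[1/k,1]\times[c/k,c-c/k]$ with its corners slightly rounded, so that the enclosed area $a_{k}$ tends to $c$. Then $\Lambda_{k}=\Phi(L\times\Gamma_{k})$ is a closed embedded Lagrangian in $\Omega$, and the periods of $\lambda$ on it lie in $a_{k}\Z$. The submanifolds:
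\begin{equation*}
Y_{0,k}=\Phi(\set{x_{0}}\times\Gamma_{k}),\qquad Y_{1,k}=\Phi(L\times\set{(1/k,c/2)})
\end{equation*}
meet transversally in one point of $\Lambda_{k}$. Let $s_{k},u_{k},w_{k}$ be given by Proposition \ref{prop:disks}. Then $A(w_{k})\to0$ and $s_{k}\to1$.

\medskip\noindent\emph{Step 2: the boundary loops converge to a translate of $\gamma$.} The maps $w_{k}$ are uniformly bounded on $\bd\D$, and hence on $\D$. After passing to a subsequence, $u_{k}(0)=w_{k}(0)$ converges to some $v\in\C^{n}$, and $\theta_{k}=\Theta(u_{k}(0))$ converges to $\theta=\Theta(v)$. Since $A(w_{k})\to0$, the power series of $w_{k}$ shows that $w_{k}\to v$ in $L^{2}(\bd\D)$. Therefore:
\begin{equation*}
u_{k}\to\gamma(\theta+\kappa)+v\quad\text{in }L^{2}(\bd\D).
\end{equation*}
The loops $u_{k}|_{\bd\D}$ take values in the closed set $X$, and the limit is continuous, so $\gamma+v\subset X\subset\Omega$. Thus $v\in V$, and by Lemma \ref{lem:translates} the curve $\gamma+v$ is a Reeb orbit in $X\cap\bd\Omega=\bigcup_{t\in[0,c]}\phi_{t}(L)$. It follows that this orbit meets $L$, say at $x$. Then $x\in P$ and $\nu(x)=v$. By \eqref{eq:Theta}, the point $p=\gamma(\theta+c/2)+v$ satisfies:
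\begin{equation*}
p=\phi_{t_{*}}(x),\quad\text{where }t_{*}=c/2+\Theta(v)-\tilde\tau(x)\in(c/4,3c/4).
\end{equation*}

\medskip\noindent\emph{Step 3: both constraints fail.} Let $Q$ be the complement of $(1/2,1]\times(c/8,7c/8)$ in $[0,1]\times[0,c]$, and define:
\begin{align*}
N&=\Phi(L\times Q)\cup\Phi(\set{x_{0}}\times[0,1]\times[0,c]),\\
\Sigma&=\Phi(L\times\set{1}\times(c/8,7c/8)).
\end{align*}
The set $N$ is compact, $\Sigma$ is an embedded Lagrangian containing $p$, and neither depends on $k$. For large $k$ we have:
\begin{equation}\label{eq:N}
Y_{0,k}\cup Y_{1,k}\subset N\qquad\text{and}\qquad\Lambda_{k}\setminus N\subset\Sigma.
\end{equation}

If $\Phi(x',r,t)=p$, then $r=1$ and $|t-t_{*}|<c$. The absence of short chords then forces $t=t_{*}$ and $x'=x$. Since $(1,t_{*})\notin Q$ and $x\ne x_{0}$, we conclude that $p\notin N$.

Now set $f_{k}=w_{k}+s_{k}\gamma(\theta_{k}+c/2)$. This is a holomorphic map with $A(f_{k})\to0$ and $f_{k}(0)\to p$. It agrees with $u_{k}$ on $I$, because $\kappa=c/2$ there. By \eqref{eq:N}, Lemma \ref{lem:small} applies with $O=\C^{n}\setminus N$, and shows that $u_{k}(\zeta_{0})$ and $u_{k}(\zeta_{1})$ both converge to $p$. For large $k$ neither point lies in $N$, so $u_{k}(\zeta_{0})\notin Y_{0,k}$ and $u_{k}(\zeta_{1})\notin Y_{1,k}$. This contradicts part (3) of Proposition \ref{prop:disks}.\hfill$\square$

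\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:isotropic}}\label{sec:isotropic}

If $0\ne v\in V$, then the segment from $\gamma(0)$ to $\gamma(0)+v$ lies in $\bd\Omega$, by Lemma \ref{lem:translates} and the convexity of $V$. So $W=0$ for a strictly convex domain, and it suffices to prove Theorem \ref{thm:isotropic}.

Suppose that $W$ is isotropic and that $L$ has no chord shorter than $c$. By \eqref{eq:plane}, $W$ lies in a symplectic subspace of dimension $2n-2$, so $\dim W\le n-1$. By invariance of domain, a closed manifold of dimension $n-1\ge1$ admits no continuous injection into $\R^{n-1}$. Since $\nu:P\to W$ is injective, $P\ne L$.

As $\lambda|_{W}=0$, equation \eqref{eq:pullback} reads $\iota^{*}\lambda=d(t+\ell)$. Consider the smooth map:
\begin{equation*}
S:L\times\R/c\Z\times W\to\R/c\Z,\qquad S(x,t,v)=t+\ell(v)+\tfrac12\omega(\iota(t,v),x).
\end{equation*}
At a point where $x=\iota(t,v)$, we have $S=t+\ell(v)$ and:
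\begin{equation*}
dS=d(t+\ell)-\iota^{*}\lambda+\lambda|_{L}=0.
\end{equation*}
Thus every value of $\tau+\ell\circ\nu:P\to\R/c\Z$ is a critical value of $S$. By Sard's theorem this map is not surjective, so it lifts to $\R$. Since $\ell\circ\nu$ is real-valued, $\tau$ lifts as well. This contradicts Theorem \ref{thm:phase}.\hfill$\square$

\subsection{Proof of Theorem \ref{thm:R4}}\label{sec:R4}

A chord shorter than $c$ is not closed, so (1) implies (2). Under (3), any chord runs along one of the orbits $\gamma+v$ and can only end where it started, so (3) implies (1).

Assume (2). If $P\ne L$, then $P$ is a compact subset of an interval in the circle $L$. Interpolating along shortest arcs in $\R/c\Z$ extends $\tau$ continuously to this interval, so $\tau$ lifts, contrary to Theorem \ref{thm:phase}. Hence $P=L$, and since $\nu$ is injective, (3) holds.

It remains to decide when such a knot exists. If there is one, then $\nu$ injects a circle into $W$, so $\dim W\ge2$. The same is true if $V$ contains a disk. In either case \eqref{eq:plane} shows that $U$ and $W$ are complementary symplectic planes. Since $\gamma$ is an embedded curve in $\gamma(0)+U$, the map $\iota$ is then a smooth embedding of $\R/c\Z\times W$.

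Suppose $L$ satisfies (3). Then $\tau$ and $\nu$ are smooth on $L$, and by \eqref{eq:pullback} the Legendrian condition is:
\begin{equation}\label{eq:lift}
d\tau=-\nu^{*}(d\ell+\lambda).
\end{equation}
So $d\nu$ never vanishes, and $\nu(L)$ is a smooth simple closed curve in $V$. Integrating \eqref{eq:lift} shows that the area it encloses is a positive multiple of $c$. The enclosed disk lies in $V$ by convexity, and it contains a smooth disk of area exactly $c$.

Conversely, let $\Delta\subset V$ be a smooth disk of area $c$. The form $-(d\ell+\lambda)$ has period $\pm c$ on $\bd\Delta$, so it equals $d\tau$ for a smooth map $\tau:\bd\Delta\to\R/c\Z$. Then $\set{\gamma(\tau(v))+v:v\in\bd\Delta}$ is a Legendrian knot satisfying (3).

Finally, if a Legendrian link has no chord with distinct endpoints, then neither do its components. So the strong conjecture only needs to be tested on knots.\hfill$\square$

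\appendix

\section{On the Gutt--Hutchings capacities}\label{sec:GH}

This appendix proves Theorem \ref{thm:GH}. We enlarge $\Omega$ slightly while keeping a systole $\gamma$ on the boundary, so that $c_{k}$ remains at most $kc$. If $c_{k}(\Omega)$ were already close to $kc$, it could barely grow, and the orbit which carries it would have to spend most of its time near $\gamma$. The index of that orbit would then be too large. Locating orbits by differentiating a spectral invariant is an idea familiar from Irie's work on equidistribution \cite{Iri21}.

\subsection{Background}

By a \emph{Hamiltonian} we mean a function $H$ on $\C^{n}\setminus\set{0}$ which is smooth, positive, and homogeneous of degree two. We topologize Hamiltonians by restricting them to the unit sphere. With the convention $\omega(-,X_{H})=dH$, the flow $\phi^{H}_{t}$ restricts to the Reeb flow on $\set{H=1}$, and closed orbits are always taken on this level. We write $c_{k}(H)$ for the capacity of the star-shaped domain $\set{H\le1}$.

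Let $\rho:\widetilde{\mathrm{Sp}}(2n)\to\R$ be the mean index, normalized to equal $2$ on one full rotation of $\C$. Let $\rho_{H}(z,T)$ be its value on the path $d\phi^{H}_{t}(z)$, $0\le t\le T$. The mean index of a closed orbit $x$ of period $T$ is $\hat\mu(x)=\rho_{H}(x(0),T)$. We use the following known results.

\begin{enumerate}
\item[(F1)] The function $\rho$ is continuous, homogeneous and conjugation invariant, and there is a constant $C_{0}$ with $|\rho(gh)-\rho(g)-\rho(h)|\le C_{0}$. For a non-degenerate closed orbit, $|\hat\mu-\mathit{CZ}|\le n-1$. See \cite{BG92,SZ92}.
\item[(F2)] If $H\le K$ then $c_{k}(H)\ge c_{k}(K)$, and $c_{k}(aH)=c_{k}(H)/a$ for $a>0$. If the Reeb flow is non-degenerate, then $c_{k}(H)$ is the period of a closed orbit with $\mathit{CZ}=2k+n-1$. See \cite[Theorem 1.1]{GH18}.
\item[(F3)] For a convex domain, $c_{1}$ is the length $c$ of a systole, and the unit vanishes in the filtered symplectic homology $\SH_{b}$ for all $b>c$. See \cite{AK22,Iri22} and \cite[Theorem 1.12]{GHR22}.
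\item[(F4)] Every closed orbit on the boundary of a uniformly convex domain in $\R^{2n}$, $n\ge2$, has $\hat\mu>2$. See \cite{EH87} and \cite[\S15.3]{Lon02}.
\end{enumerate}

Approximating by non-degenerate Hamiltonians and using (F1) and (F2), we see that:
\begin{equation}\label{eq:carrier}
\text{every $H$ has a closed orbit of period $c_{k}(H)$ with $\hat\mu\le2k+2n$.}
\end{equation}

\subsection{Two lemmas}

The first lemma is a consequence of the uniform vanishing of continuation maps, for which see \cite[\S3]{GS18}.

\begin{lemma}\label{lem:linear}
If $\Omega$ is a convex domain with systole of length $c$, then $c_{k}(\Omega)\le kc$ for all $k$.
\end{lemma}
\begin{proof}
We use the description of $c_{k}$ in \cite[Appendix A]{Can26}, and take all slopes outside the spectrum. The equivariant groups $\SH^{\mathit{eq}}_{a}$, $a>0$, contain classes $e_{j}=\mathit{PSS}(u^{-j}1)$ for $j\ge0$. These are preserved by continuation and satisfy $ue_{j}=e_{j-1}$, where $e_{-1}=0$. If $e_{k-1}=0$ in $\SH^{\mathit{eq}}_{a}$, then $c_{k}\le a$. There is also the Gysin exact sequence \cite{BO17}, which commutes with continuation:
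\begin{equation*}
\SH_{a}\longrightarrow\SH^{\mathit{eq}}_{a}\overset{u}{\longrightarrow}\SH^{\mathit{eq}}_{a}.
\end{equation*}
The continuation map $\SH_{a}\to\SH_{a+b}$ is the pair-of-pants product with the unit of $\SH_{b}$, so by (F3) it vanishes for $b>c$.

If $e_{j-1}=0$ in $\SH^{\mathit{eq}}_{a}$, then $e_{j}$ comes from $\SH_{a}$, and therefore vanishes in $\SH^{\mathit{eq}}_{a+b}$. By induction, $e_{k-1}$ vanishes at every slope greater than $kc$.
\end{proof}

For a closed orbit $x$, write $\langle f\rangle_{x}$ for the time average of a function $f$ along $x$.

\begin{lemma}\label{lem:derivative}
Let $K_{\sigma}=K-\sigma f$, $0\le\sigma\le\sigma_{0}$, be Hamiltonians, with $K$ and $f$ real analytic and $f\ge0$. Put $g(\sigma)=c_{k}(K_{\sigma})$. For almost every $\sigma$, every closed orbit $x$ of $K_{\sigma}$ of period $g(\sigma)$ satisfies $g'(\sigma)=g(\sigma)\langle f\rangle_{x}$.
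\end{lemma}
\begin{proof}
The function $g$ is non-decreasing, and so it is differentiable almost everywhere. The set:
\begin{equation*}
\set{(\sigma,T,z):0<\sigma<\sigma_{0},\ T>0,\ K_{\sigma}(z)=1,\ \phi_{T}^{K_{\sigma}}(z)=z}
\end{equation*}
is real analytic, and hence is a countable union of smooth submanifolds. Along a smooth path in this set, the period $T=\int_{x}\lambda$ of the corresponding orbit $x$ varies by:
\begin{equation}\label{eq:variation}
\delta T=\int_{0}^{T}\omega(\delta x,\dot x)\,dt=\int_{0}^{T}dK_{\sigma}(\delta x)\,dt=T\langle f\rangle_{x}\,\delta\sigma.
\end{equation}

By Sard's theorem we may discard the critical values of $\sigma$ on each of the submanifolds. Near any remaining point, \eqref{eq:variation} shows that $T$ is a smooth function $T_{i}(\sigma)$ of $\sigma$ alone on the submanifold, with $T_{i}'=T\langle f\rangle_{x}$. Countably many such functions suffice. For each $i$ we have $g'=T_{i}'$ at every non-isolated point of $\set{g=T_{i}}$ where $g$ is differentiable, and the isolated points are countable. The lemma follows.
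\end{proof}

\subsection{Proof of Theorem \ref{thm:GH}}

Let $\Omega=\set{H\le1}$, and let $\gamma$ be a systole, of length $c$. By (F4) we can write $\hat\mu(\gamma)=2+4\eta$ with $\eta>0$. Fix an integer $m\ge1$ with $m\eta\ge C_{0}$. Choose $f\ge0$, smooth and homogeneous of degree two on $\C^{n}\setminus\set{0}$, which vanishes exactly on the cone over $\gamma$.

\medskip\noindent\emph{Step 1: orbits which stay near $\gamma$ have large index.} The continuous function $\rho_{H}(-,mc)$ equals $m(2+4\eta)$ on $\gamma$. By compactness there is $M>0$ such that the inequality:
\begin{equation}\label{eq:block}
\rho_{K}(z,mc)>m\big(2+3\eta-Mf(z)\big)\quad\text{for all }z\in\set{K=1}
\end{equation}
holds for $K=H$. It then holds for all $K$ in a convex, $C^{2}$-open neighbourhood $\mathcal{N}$ of $H$, which we may assume consists of Hamiltonians of uniformly convex domains.

Let $x$ be a closed orbit of $K\in\mathcal{N}$, of period $T$. By (F1), for all $t$ and all $J\ge1$:
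\begin{equation*}
\rho_{K}(x(t),Jmc)\ge\sum_{j=0}^{J-1}\rho_{K}(x(t+jmc),mc)-JC_{0}.
\end{equation*}
Average over $t\in[0,T]$, divide by $Jm$, and let $J\to\infty$. Using \eqref{eq:block} and $C_{0}\le m\eta$, we obtain:
\begin{equation}\label{eq:average}
\frac{c\,\hat\mu(x)}{T}\ge2+2\eta-M\langle f\rangle_{x}.
\end{equation}

\medskip\noindent\emph{Step 2: enlarging the domain.} Fix $\sigma_{0}>0$ with $H-\sigma_{0}f\in\mathcal{N}$. Since $f$ and $df$ vanish along $\gamma$, the curve $\gamma$ is still a closed orbit of $H-\sigma_{0}f$, of period $c$. Lemma \ref{lem:linear} therefore gives $c_{k}(H-\sigma_{0}f)\le kc$ for all $k$. Choose $\epsilon\in(0,1)$ so small that:
\begin{equation}\label{eq:epsilon}
\frac{2}{1-\epsilon}<2+\eta\qquad\text{and}\qquad(1-\epsilon)e^{\sigma_{0}\eta/M}>1+\epsilon.
\end{equation}

Approximating by polynomials on the unit sphere, choose real analytic homogeneous functions $\tilde H\le H$ and $\tilde f\ge f$ which are $C^{2}$-close to $H$ and $f$. We take them so close that $K_{\sigma}=\tilde H-\sigma\tilde f$ lies in $\mathcal{N}$ for $0\le\sigma\le\sigma_{0}$, and that $(1+\epsilon)K_{\sigma_{0}}\ge H-\sigma_{0}f$. By (F2), the non-decreasing function $g(\sigma)=c_{k}(K_{\sigma})$ satisfies:
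\begin{equation}\label{eq:ends}
g(0)\ge c_{k}(\Omega)\qquad\text{and}\qquad g(\sigma_{0})\le(1+\epsilon)kc.
\end{equation}

\medskip\noindent\emph{Step 3: conclusion.} By \eqref{eq:epsilon}, all large $k$ satisfy $2k+2n\le(2+\eta)(1-\epsilon)k$. Take such a $k$, and suppose that $c_{k}(\Omega)>(1-\epsilon)kc$. For each $\sigma$, the orbit $x$ of $K_{\sigma}$ provided by \eqref{eq:carrier} has period $T=g(\sigma)>(1-\epsilon)kc$, and so $c\hat\mu(x)/T\le2+\eta$. By \eqref{eq:average}:
\begin{equation*}
\langle\tilde f\rangle_{x}\ge\langle f\rangle_{x}\ge\eta/M.
\end{equation*}
Lemma \ref{lem:derivative} now gives $(\log g)'\ge\eta/M$ almost everywhere. Since $g$ is non-decreasing, this and \eqref{eq:epsilon} imply:
\begin{equation*}
g(\sigma_{0})\ge e^{\sigma_{0}\eta/M}g(0)>(1+\epsilon)kc,
\end{equation*}
which contradicts \eqref{eq:ends}. Hence $c_{k}(\Omega)\le(1-\epsilon)kc$ for all large $k$. As $c=c_{1}(\Omega)$ by (F3), the theorem follows.\hfill$\square$

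\begin{thebibliography}{GHR22}

\bibitem[AK22]{AK22} A. Abbondandolo and J. Kang, \emph{Symplectic homology of convex domains and Clarke's duality}, Duke Math. J. \textbf{171} (2022).

\bibitem[Arn86]{Arn86} V. I. Arnol'd, \emph{First steps in symplectic topology}, Russian Math. Surveys \textbf{41} (1986).

\bibitem[BG92]{BG92} J. Barge and \'E. Ghys, \emph{Cocycles d'Euler et de Maslov}, Math. Ann. \textbf{294} (1992).

\bibitem[BO17]{BO17} F. Bourgeois and A. Oancea, \emph{$S^{1}$-equivariant symplectic homology and linearized contact homology}, Int. Math. Res. Not. (2017).

\bibitem[Can26]{Can26} D. Cant, \emph{The strong Arnol'd chord conjecture for the boundary of a uniformly convex domain in $\R^{4}$}, arXiv:2606.23663.

\bibitem[Che98]{Che98} Yu. V. Chekanov, \emph{Lagrangian intersections, symplectic energy, and areas of holomorphic curves}, Duke Math. J. \textbf{95} (1998).

\bibitem[Cla79]{Cla79} F. H. Clarke, \emph{A classical variational principle for periodic Hamiltonian trajectories}, Proc. Amer. Math. Soc. \textbf{76} (1979).

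\bibitem[CM18]{CM18} K. Cieliebak and K. Mohnke, \emph{Punctured holomorphic curves and Lagrangian embeddings}, Invent. Math. \textbf{212} (2018).

\bibitem[EH87]{EH87} I. Ekeland and H. Hofer, \emph{Convex Hamiltonian energy surfaces and their periodic trajectories}, Comm. Math. Phys. \textbf{113} (1987).

\bibitem[FL26]{FL26} S. Faisal and Y. Li, \emph{Lagrangian capacity and chain level string topology}, arXiv:2606.20051.

\bibitem[GH18]{GH18} J. Gutt and M. Hutchings, \emph{Symplectic capacities from positive $S^{1}$-equivariant symplectic homology}, Algebr. Geom. Topol. \textbf{18} (2018).

\bibitem[GHR22]{GHR22} J. Gutt, M. Hutchings, and V. G. B. Ramos, \emph{Examples around the strong Viterbo conjecture}, J. Fixed Point Theory Appl. \textbf{24} (2022).

\bibitem[Gro85]{Gro85} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985).

\bibitem[GS18]{GS18} V. L. Ginzburg and J. Shon, \emph{On the filtered symplectic homology of prequantization bundles}, Internat. J. Math. \textbf{29} (2018).

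\bibitem[Iri21]{Iri21} K. Irie, \emph{Equidistributed periodic orbits of $C^{\infty}$-generic three-dimensional Reeb flows}, J. Symplectic Geom. \textbf{19} (2021).

\bibitem[Iri22]{Iri22} K. Irie, \emph{Symplectic homology of fiberwise convex sets and homology of loop spaces}, J. Symplectic Geom. \textbf{20} (2022).

\bibitem[Kan26]{Kan26} J. Kang, \emph{On the strong Arnold chord conjecture for convex contact forms}, J. Topol. (2026), arXiv:2304.07016.

\bibitem[KZ24]{KZ24} J. Kang and J. Zhang, \emph{Strong Arnold chord conjecture via normalized capacities}, arXiv:2404.05150.

\bibitem[Lon02]{Lon02} Y. Long, \emph{Index theory for symplectic paths with applications}, Progress in Mathematics 207, Birkh\"auser, 2002.

\bibitem[Moh01]{Moh01} K. Mohnke, \emph{Holomorphic disks and the chord conjecture}, Ann. of Math. \textbf{154} (2001).

\bibitem[MS12]{MS12} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

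\bibitem[Rab78]{Rab78} P. H. Rabinowitz, \emph{Periodic solutions of Hamiltonian systems}, Comm. Pure Appl. Math. \textbf{31} (1978).

\bibitem[Sik91]{Sik91} J.-C. Sikorav, \emph{Quelques propri\'et\'es des plongements lagrangiens}, M\'em. Soc. Math. France \textbf{46} (1991).

\bibitem[Sik94]{Sik94} J.-C. Sikorav, \emph{Some properties of holomorphic curves in almost complex manifolds}, in Holomorphic curves in symplectic geometry, Birkh\"auser, 1994.

\bibitem[Sma65]{Sma65} S. Smale, \emph{An infinite dimensional version of Sard's theorem}, Amer. J. Math. \textbf{87} (1965).

\bibitem[SZ92]{SZ92} D. Salamon and E. Zehnder, \emph{Morse theory for periodic solutions of Hamiltonian systems and the Maslov index}, Comm. Pure Appl. Math. \textbf{45} (1992).

\bibitem[Wei78]{Wei78} A. Weinstein, \emph{Periodic orbits for convex Hamiltonian systems}, Ann. of Math. \textbf{108} (1978).

\bibitem[Zil16]{Zil16} F. Ziltener, \emph{On the strict Arnold chord property and coisotropic submanifolds of complex projective space}, Int. Math. Res. Not. (2016).

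\end{thebibliography}
\end{document}
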